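\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathcal P}
\newcommand{\WW}{\mathcal W}
\newcommand{\EE}{\mathcal E}
\newcommand{\GG}{\mathcal G}
\newcommand{\NN}{\mathcal N}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sM}{\mathsf M}
\newcommand{\pe}{\mathrel{{+}{=}}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}

\title{Non-periodic first bifurcations from\\ Morse--Smale diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Newhouse and Palis conjectured that a generic arc of diffeomorphisms leaves the Morse--Smale set through a bifurcation of periodic orbits or of their invariant manifolds. We disprove the conjecture for smooth arcs. Every closed manifold of large dimension carries an open set of arcs, starting at Morse--Smale diffeomorphisms, whose first bifurcation is a Kupka--Smale diffeomorphism with finitely many periodic points and an infinite minimal set.
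\end{abstract}

\section{Introduction}

A Morse--Smale diffeomorphism has finitely many non-wandering points, all hyperbolic, and its invariant manifolds meet transversally. These are the simplest structurally stable systems, and a basic question of bifurcation theory is how an arc $(f_\mu)$ can leave them. There are two classical mechanisms:
\begin{description}
\item[(NH)] a periodic orbit that is not hyperbolic appears;
\item[(NT)] two invariant manifolds of hyperbolic periodic orbits meet non-transversally.
\end{description}
A diffeomorphism with neither defect is called Kupka--Smale. Newhouse and Palis \cite{NP} conjectured that, for generic arcs, the first bifurcation is of one of these two types. Newhouse, Palis and Takens \cite{NPT} proved this under the assumption that the limit set is still finite at the bifurcation.

Bonatti and Viana proposed that, on the boundary of the larger class of hyperbolic systems, Kupka--Smale diffeomorphisms should occur with positive probability \cite[Conjecture 3.33]{BDV}. Horita, Muniz and Sabini proved this for circle maps \cite{HMS1} and for surface diffeomorphisms \cite{HMS2}, by excluding parameters in families with a cubic tangency. Leplaideur and Rios \cite{LR} gave explicit examples. These arcs start from chaotic systems. Starting from simple dynamics, one can create an invariant circle without periodic points by a quasi-periodic saddle-node bifurcation \cite{Ch}, but the corresponding parameters form Cantor sets separated by resonances. None of these constructions yields an open set of arcs, so none contradicts the conjecture. We show that it is false.

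\begin{maintheorem}\label{main}
There are integers $m_0$ and $r$ with the following property. For every closed manifold $M$ of dimension at least $m_0$ there is an open set $\mathcal U\subset C^0([0,1],\mathrm{Diff}^r(M))$, containing $C^\infty$ arcs, such that every $(f_\mu)\in\mathcal U$ has a parameter $\mu^*\in(0,1)$ for which
\begin{itemize}
\item[(a)] $f_\mu$ is Morse--Smale for all $\mu<\mu^*$;
\item[(b)] $f_{\mu^*}$ has finitely many periodic points, all hyperbolic;
\item[(c)] the stable and unstable manifolds of these points are transverse;
\item[(d)] $f_{\mu^*}$ has an infinite minimal set. In particular, its limit set is uncountable and it does not satisfy Axiom A.
\end{itemize}
\end{maintheorem}

The theorem concerns every arc in $\mathcal U$, with no exclusion of parameters. Hence the conjecture fails for $C^k$ arcs whenever $r\le k\le\infty$, both in the Baire sense and in the probabilistic sense. The integers $m_0$ and $r$ are large, and we do not compute them. The method says nothing about surfaces.

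The bifurcation is a saddle-node in which a Cantor set replaces the periodic orbit. It is governed by a renormalization with one unstable direction, and the difficulty is to remove all the other unstable directions. We do so with a map that simulates itself and corrects its own errors. Self-simulation comes from G\'acs \cite{G} and from Durand, Romashchenko and Shen \cite{DRS}. The cancellation of first-order errors by repetition in different frames is modelled on dynamically corrected gates \cite{KV}. We compute with commutators of shears as Ben-Or and Cleve do \cite{BC}, and generate jets in the manner of Anders\'en and Lempert \cite{AL}. Prescribing renormalized maps, and their dependence on parameters, is a theme of Turaev \cite{T} and Berger \cite{B}. What we need from these ideas is proved below.

\section{The families}\label{s:fam}

We use the maximum norm and write $B(R)=\{|x|\le R\}$. The $C^r$ norm is $\|\cdot\|_r$. The construction involves a large power of two, $n$, and further parameters, chosen in this order: a dimension $d$, an even integer $\ell$, the smoothness $r$, the exponent of a negative power $\delta$ of $n$, a precision $K\ge r$, a radius $R$, and finally $n$.

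An exponent is \emph{absolute} if it depends on none of these parameters. The letter $C$ denotes exponents depending only on $d$ and $\ell$. Constants in $O(\cdot)$, and the word ``bounded'', may depend on every parameter except $n$. A quantity is \emph{negligible} if it is $O(n^{-K'})$, where $K'\to\infty$ as $K\to\infty$.

\subsection{Letters and words}

We write $x_i\pe f$ for the shear of $\R^d$ that adds to $x_i$ a function $f$ of the other coordinates. The \emph{affine letters} are $\iota=\id$ and
\[
T^\pm:x_1\pe\pm1,\qquad E^\pm_{1j}:x_1\pe\pm x_j,\qquad E^\pm_{j1}:x_j\pe\pm x_1,\qquad H^\pm:x_1\mapsto2^{\pm1}x_1 .
\]
The other letters are $Q^\pm:x_1\pe\pm x_2x_3$, the fold $F:x_1\mapsto x_1^2$, and two \emph{cost letters} $\Pi^\pm$. The latter act as the identity and have cost $\pm x_1$. All other letters have cost zero.

Words are read from left to right. The \emph{value} of a word, denoted by the same symbol, is the composition of its letters. Its \emph{cost} at a point is the sum of the costs along the orbit of that point. If the letters of $w=a_1\cdots a_N$ are replaced by $a_j+X_j$, the \emph{error} of $w$ is the first-order variation
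\[
\dot w=\sum_j D(a_N\circ\dots\circ a_{j+1})\,X_j\circ(a_{j-1}\circ\dots\circ a_1).
\]

The affine letters generate the dyadic translations, $SL_d(\Z)$, and the diagonal matrices with entries in $2^{\Z}$. If $f,g$ do not involve $x_i,x_j$, then
\begin{equation}\label{comm}
\text{the commutator of }\ x_i\pe f\ \text{ and }\ x_j\pe g\,x_i\ \text{ is }\ x_j\pe\pm fg .
\end{equation}
So every monomial shear is a word. Likewise, the commutator of $x_1\pe f$ with a cost letter has value $\id$ and cost $\pm f$. We fix a word $\Theta$ with value $\id$ and cost $\sum_jx_j^\ell$.

\subsection{Systems and their renormalization}

In Section \ref{ss:cycle} we construct a cyclic word $(a_s)_{s\in\Z/N}$, a power $S\ge n^{10}N$ of $n$, a radius $R'\in[n,n^2]$, and a class of polynomial perturbations of this word, called \emph{split}. Write the cost of $a_s$ as $\sigma_sx_1$. Fix $d'\ge d$ and put
\[
\Omega=B(R')\times[-1,1]\times B(1)\subset\R^d\times\R\times\R^{d'},\qquad \Omega_0=B(R)\times[-1,1]\times B(1).
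\]
A \emph{system} is a sequence of continuous maps on $\Omega$, indexed by $s\in\Z/N$, of the form
\[
g_s(x,y,w)=\big(a_s(x)+\Delta_s,\ \ y+\eps(u+S^4y^2+\sigma_sx_1+\psi_s),\ \ \Gamma_s\big).
\]
Here $u\in\R$ and $0<\eps\le\delta^2$, and the functions $\Delta_s,\psi_s,\Gamma_s$ of $(x,y,w)$ satisfy:
\begin{itemize}
\item[$(H_1)$] On $\Omega_0$ we have $\Delta_s=X_s(x,y)+Z_s$, where $X$ is split with coefficients at most $n^{C_1}\delta$, and
\[
\|Z_s\|_r\le\delta,\qquad\|\Gamma_s\|_r\le\delta,\qquad\|\psi_s\|_r\le S^{-40}.
\]
\item[$(H_2)$] On $\Omega$ we have $|\Delta_s|\le\sqrt\delta$ and $-S^{-20}\le\psi_s\le S^4$.
\end{itemize}
The exponent $C_1$ is chosen in Section \ref{ss:ind}. The decompositions above are part of the data of a system, and continuity refers to the norms in $(H_1)$.

A \emph{segment} is a finite or infinite orbit under $g_s,g_{s+1},\dots$ all of whose steps start in $\Omega$. A \emph{round} is a segment of $N$ steps starting at position $0$.

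\begin{prop}\label{renorm}
To every system $g$ with $|u|\le n^3$ one can associate a system $g'$, depending continuously on $g$, a number $0<\kappa'\le S^{-12}$, and charts $\phi_s:\Omega\to\Omega_0$ with disjoint images, such that:
\begin{itemize}
\item[(a)] Every point of $\phi_s(\Omega)$ starts a round, and $g'_s$ is this round read in $\phi_s$ and (an extension of) $\phi_{s+1}$. Thus consecutive rounds starting in the charts correspond to a segment of $g'$. If that segment changes $y$ by $\eps'\theta$, the rounds change it by $\eps\kappa'\theta+O(\eps S^{-38})$.
\item[(b)] If $u\le-S^{-20}$ then $u'<-S^{-20}$. If $u=n^3$ then $u'>n^3$.
\item[(c)] Suppose $u\ge-S^{-20}$. A round that is preceded in a segment by two steps, and does not start in a chart, increases $y$ by at least $\eps S^{-10}$.
\end{itemize}
\end{prop}

Section \ref{s:arg} proves this proposition. Section \ref{s:proof} embeds a family of systems in an arc of diffeomorphisms.

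\section{Overview of the construction}

\paragraph{A word that describes itself.} Each position $s$ is coded by a point $p_s$. After rescaling, the whole word $a_0\cdots a_{N-1}$ sends $p_s+\rho\xi$ to $p_{s+1}+\rho\,a_s(\xi)$ for a very small $\rho$. The unperturbed word is therefore, to high precision, a fixed point of renormalization.

\paragraph{Correction of errors.} Renormalization magnifies perturbations. However, if equal letters carry equal errors, these can be cancelled to first order, up to a change of coordinates, by inserting words whose value is the identity. The fold is needed to cancel an error in the Jacobian. It is cheap to reproduce at small scales because it is homogeneous.

\paragraph{Two counters.} A general perturbation treats different occurrences of a letter differently. We therefore correct twice, with one correction nested in the other. Each correction has a counter, and no part of the word reads both counters. After one renormalization, any perturbation is a sum of terms that depend simply on one counter or on the other. These are the split perturbations, and the next renormalization removes them.

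\paragraph{The drift.} The coordinate $y$ accumulates cost, and orbits that do not follow the code pay more. The mean drift $u$ cannot be corrected. It is the only unstable direction.

\section{Arguments in the smooth setting}\label{s:arg}

\subsection{Induction ingredients}

\subsubsection{Tame words}

A word of length at most $n^C$ is \emph{tame} along an orbit if each subword has derivative at most $n^C$ on the complex ball of radius $n^{-C}$ about the point where the orbit enters it. Add vectors $e_j$ after the letters of a tame word. For a larger $C$, the resulting orbit is holomorphic in the $e_j$, with derivative at most $n^C$, as long as $|e_j|\le n^{-C}$. In particular, an $\eta$-pseudo-orbit with $\eta\le n^{-C}$ stays within $n^C\eta$ of the orbit.

\begin{lemma}\label{pert}
Let $w$ be tame along orbits $x_j(z)$ that are bounded and holomorphic for $|z|\le n$, and real for real $z$. Perturb its letters by fields with $\|X_j\|_r\le\eta\le n^{-C}$. In the $C^r$ norm on bounded sets of real $z$, each $x_j$ moves by $O(n^C\eta)$, and the last one moves by
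\[
\dot w(x_0)+O(n^C\eta^2+n^{C-r}\eta).
\]
\end{lemma}

\begin{proof}
The perturbed orbit $\tilde x_j$ is obtained by taking $e_j=X_j(\tilde x_{j-1})$. Induction on $j$ gives the first assertion, and the terms nonlinear in the $e_j$ are $O(n^C\eta^2)$. So is $X_j(\tilde x_{j-1})-X_j(x_{j-1})$, except for its terms containing $D^rX_j$. Those have $r$ factors that are first derivatives of $x_{j-1}$ or $\tilde x_{j-1}$, each $O(1/n)$ by Cauchy's estimate.
\end{proof}

The proof also applies when the $X_j$ depend on extra variables whose derivatives of order $i\ge1$ are $O(n^{-i})$.

Let $\theta\in[-1,1]$ be dyadic, with $O(\log n)$ digits. The shears $x_i\pe\theta x_j$ and $x_i\pe\theta$ are words of length $O(\log^3n)$ whose subwords have bounded coefficients. Indeed, \eqref{comm} produces the coefficient $2^{-m}$ from $2^{-\lfloor m/2\rfloor}$ and $2^{-\lceil m/2\rceil}$, and we then add the digits of $\theta$.

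\subsubsection{Jets}

Put $f=H^-\circ T^-\circ F\circ T^+$, that is, $x_1\mapsto x_1+x_1^2/2$. Let $\GG$ be the semigroup of $(K+2)$-jets at $0$ generated by $f$, $Q^\pm$ and the linear letters. Let $\Lambda_j$ be the additive semigroup of homogeneous fields $P$ of degree $j$ such that $\GG$ contains some $\id+P+O(|x|^{j+1})$.

\begin{lemma}\label{jets}
For $d\ge3$ and $2\le j\le K+2$, the set $\Lambda_j$ is a group and spans the homogeneous fields of degree $j$. Consequently $\GG$ is a group.
\end{lemma}

\begin{proof}
The homogeneous fields of degree $j$ form the sum of two inequivalent irreducible $SL_d$-modules, one of which consists of the divergence-free fields. The closed cone generated by $\Lambda_j$ is invariant under $SL_d(\Z)$ and contains $\pm x_2^j\partial_1$. So it is the whole space as soon as it contains a line of fields with nonzero divergence. In that case the cone itself is the whole space, and $\Lambda_j$ is a group because its elements are rational.

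For $j=2$, conjugate $f$ by a sign change to obtain such a line. For $j>2$, induction gives $g\in\GG$ with $f\circ g=\id+O(|x|^j)$. Let $h$ be the shear $x_1\pe x_2^{j-1}$. For $i\in\Z$, the leading term of $h^{-i}\circ f\circ h^i\circ g$ is $i\,x_1x_2^{j-1}\partial_1$ plus a fixed field. Let $i\to\pm\infty$.
\end{proof}

\subsubsection{Correcting a letter}

Let $\hat b=b$ for each letter, except that $\hat T^\pm$ is the above word for $x_1\pe\pm n^{-3}$. Put $\lambda=n^{-1/\ell}$.

Consider two vertices, $0$ and $1$. The \emph{symbols} are all the letters at vertex $0$, the affine letters at vertex $1$, and arrows $\to$ from $0$ to $1$ and $\leftarrow$ from $1$ to $0$. The arrows act as the identity. A \emph{labelled path} is a word in these symbols with matching vertices, in which each occurrence of a symbol has a label $p\in\R^2$.

An \emph{error of degree $k$} assigns to each symbol $a$ a field $X_a(p,x)$, polynomial of degree at most $k$ in $p$ and in $x$. An occurrence of $a$ with label $p$ is perturbed by $X_a(p,\cdot)$. We write $X^i$ for the family of errors of the affine letters at vertex $i$, and $|X|$ for the largest coefficient.

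\begin{lemma}\label{correct}
Given $k$, there are a linear map $v$ from families $X^i$ to polynomial fields and, for large $n$, labelled paths $W_b$ from $0$ to $1$, one for each letter $b$, such that:
\begin{itemize}
\item[(a)] $W_b$ has length $O(n^5)$, begins with $\Theta^{n^5}$ and ends with $\iota\to$. The final arrows of the $W_b$ share one label. Otherwise the labels of all these paths are distinct, bounded and $n^{-6}$-separated.
\item[(b)] On the complex cube $|x|\le2\lambda$, the path $W_b$ is tame, its prefixes are bounded in $C^2$, and it differs negligibly from $\hat b$. Apart from $\Theta^{n^5}$ and one occurrence of $\hat b$, cost letters appear only in subwords of bounded length with value $\id$ and cost $0$.
\item[(c)] On the same cube, for every error of degree $k$,
\[
\dot W_b=v(X^1)\circ\hat b-D\hat b\;v(X^0)
\]
up to a negligible multiple of $|X|$.
\end{itemize}
\end{lemma}

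\begin{proof}
For $c\in\{0,\dots,k\}^2$, let $(a,c)$ be an \emph{averaged symbol} whose error is the mean of $X_a(p,\cdot)$ over the unit circle about $c$. These means determine $X_a$.

A change of coordinates by fields $v^0,v^1$ gives a symbol $a$ from vertex $i$ to vertex $j$ the error $v^j\circ a-Da\,v^i$. Call this a \emph{coboundary}. No nonzero field commutes with all affine letters. So we can choose a linear map $v$, depending only on the errors of the symbols $(a,0)$ with $a$ affine and taking values of degree at most $k$, that recovers each such field from its coboundary.

Assertion (c) will follow from (b) for coboundaries. We therefore subtract the coboundary of $v(X^0),v(X^1)$. The result lies in the finite-dimensional space $\EE$ of errors with $v(X^0)=v(X^1)=0$, of degree at most $k$, except that the non-affine letters may have degree $2k$ in $x$.

The \emph{cost relations} are the words
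\[
\Pi^+\Pi^-,\qquad \Sigma\,\Pi^+\Sigma^{-1}\Pi^-\Pi^-,\qquad \Pi^+T_e\,\Pi^-\Pi^-T_e\,\Pi^+T_e^{-2},
\]
where $\Sigma=2\,\id$ and $T_e$ is the translation by $e=e_i+e_j$. They have value $\id$ and cost $0$. A \emph{null word} is a closed path at vertex $0$, in averaged symbols, whose $(K+2)$-jet at the origin is $\id$ and whose cost letters occur only in cost relations.

\smallskip\noindent\emph{Step 1. If $X\in\EE$ and $\dot w(0)=0$ for every null word $w$, then $X=0$.}

Let $w_1,w_2$ be closed paths without cost letters and with equal values. Let $z$ be a dyadic point along whose orbit under $w_1$ all folds occur at points with $x_1\in2^\Z$. Precede both paths by the translation by $z$. By Lemma \ref{jets}, one suffix completes both to null words. Hence $\dot w_1(z)=\dot w_2(z)$. For the relations used below such points are Zariski dense, so $\dot w_1=\dot w_2$. Similarly, the cost relations have zero error. Exchanging $(a,c)$ and $(a,0)$ shows that $X$ does not depend on labels.

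Thus $\gamma(g)=(Dg)^{-1}\dot g$ is a cocycle on the group generated by the affine letters at vertex $0$:
\[
\gamma(g\circ h)=h^*\gamma(g)+\gamma(h).
\]
The operator $\Sigma^*$ multiplies terms of degree $j$ by $2^{j-1}$. After subtracting a coboundary we may therefore assume that $\gamma(\Sigma)=Ax$ is linear. The relation $\Sigma\circ T_z=T_z^2\circ\Sigma$ gives
\[
Az+\gamma(T_z)=\Sigma^*(1+T_z^*)\gamma(T_z).
\]
Comparing top degrees shows that $\gamma(T_z)$ is constant, and then $A=0$. Subtracting the coboundary of a linear field, we get $\gamma(T_z)=0$. For linear $g$, the field $\gamma(g)$ is now invariant under translations and under $\Sigma$, so it vanishes. Hence $X^0$ is a coboundary, and $X^0=0$ because $v(X^0)=0$.

In the same way $X^1=0$. The relations $\to a\leftarrow\ =a$ for affine $a$ then show that the arrows have no error. Since $Q^+$ conjugates integer translations to affine words and commutes with $\mathrm{diag}(4,2,\dots,2)$, we get $X_{Q^\pm}=0$.

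The fold commutes with translations and dilations of $x_2,\dots,x_d$, so $X_F$ is parallel to $\partial_1$. The relation $E^+_{21}\circ F=F\circ(x_2\pe x_1^2)$ gives $X_F=0$. Finally, the cost relations say that $X_{\Pi^-}=-X_{\Pi^+}$, that this field is homogeneous of degree two, and that its second differences vanish.

\smallskip\noindent\emph{Step 2. Spanning.}

Let $J$ be the space of $K$-jets of fields at $0$. Suppose $\mathcal Y\subset\mathrm{Hom}(\EE,J)$ is a family such that $Y(X)(0)=0$ for all $Y\in\mathcal Y$ only if $X=0$. We claim that the maps $h^*Y$, with $h\in\GG$ and $Y\in\mathcal Y$, span $\mathrm{Hom}(\EE,J)$ with nonnegative coefficients.

Otherwise some nonzero functional $Y\mapsto\sum_\nu l_\nu(Y(X_\nu))$ is nonnegative on all of them, where $(X_\nu)$ is a basis of $\EE$. Let $j$ be the highest degree on which some $l_\nu$ is nonzero. Suppose $j\ge1$. Take $h=A\circ g^i$, with $A$ linear and $g=\id+P+\cdots$, where $P\in\Lambda_{j+1}$. Letting $i\to\pm\infty$ gives
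\[
\sum_\nu l_\nu\big(DP\cdot A^{-1}Y(X_\nu)(0)\big)=0.
\]
The matrices $A^{-1}$ span all matrices. So for each $i$, the vector $\sum_\nu l_\nu(\partial_iP)X_\nu$ is annihilated by all the maps $Y(\cdot)(0)$, and hence is zero. By Lemma \ref{jets}, the $l_\nu$ vanish in degree $j$, a contradiction. If $j=0$, the same argument applies, with equality obtained from the fact that the diagonal sign matrices of determinant one add up to zero.

By Step 1, the claim applies to the errors $\dot w$ of null words. It also applies to their brackets $[V,\dot w]$ with the linear fields $V=x_i\partial_j$, $i\ne j$. In each case we fix a finite subfamily that spans positively.

\smallskip\noindent\emph{Step 3. Every element of $\mathrm{Hom}(\EE,J)$ of size $O(n^5)$ is, within $O(n^{-K})$, the jet of the error of a null word $\NN$ of length $O(n^5)$.}

Errors of consecutive null words add in $J$. Represent $h\in\GG$ and its inverse by words $h,\bar h$. The error of the null word $h\,w^i\,\bar h$ is $i\,h^*\dot w$ plus a fixed term. These words provide coarse adjustments.

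For fine adjustments, let $E$ be the word for the time-$2^{-m}$ map of $V$. The errors of
\[
h\,E\,w\,E^{-1}\bar h\qquad\text{and}\qquad h\,w\,E\,E^{-1}\bar h
\]
differ by $2^{-m}h^*[V,\dot w]+O(4^{-m})$. For $m$ at least some $m_1$, these differences, multiplied by $2^m$, span positively with uniform constants.

Put into $\NN$ a large fixed number of copies of the second word, for each member of the finite subfamily and each $m$ with $m_1\le m\le K\log_2n$. Next choose the multiplicities $i=O(n^5)$ so that the total error is within $O(1)$ of the target. Finally, for $m=m_1,m_1+1,\dots$, replace some copies of the second word by the first. Rounding down nonnegative coefficients reduces the discrepancy to $O(2^{-m})$ at stage $m$, with a uniform constant. Hence a bounded number of copies suffices at each stage.

\smallskip\noindent\emph{Step 4. Assembly.} We take
\[
W_b=\Theta^{n^5}\;\NN_1^{\,k+1}\;\hat b\;\NN_2^{\,k+1}\;\iota\to .
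\]
First choose the labels outside the $\NN_i$. The error of $\hat b$ can be written as $D\hat b\,Y+Y'\circ\hat b$, with $Y,Y'$ polynomial and linear in $X$. For $b=F$ this is division of the first component by $x_1$, and otherwise $\hat b$ is invertible. By Step 3, choose $\NN_1^{k+1}$ to cancel the jet of $Y$ and of the error of $\Theta^{n^5}$. Choose $\NN_2^{k+1}$ to cancel the jet of $Y'$ and of the error of $\iota\to$.

Give the $k+1$ copies of each occurrence of $(a,c)$ labels that form a regular polygon on the unit circle about $c$. Such a polygon computes the mean of polynomials of degree $k$ exactly. We can rotate the polygons one at a time to obtain (a).

On $|x|=O(\lambda)$, a product of $O(n^5)$ of the null words above differs from the identity by $O(n^5\lambda^{K})$, which is negligible. So are the error terms of order greater than $K$. This gives (b) and (c).
\end{proof}

To each letter $a$ associate a word $\zeta(a)$ in the $\hat b$ with value $x\mapsto n^{-3}a(n^3x)$. For $Q^\pm$, divide $x_1$ by $n^3$, apply $Q^\pm$, and multiply back. For $F$, apply $F$ and multiply $x_1$ by $n^3$. Otherwise take $\hat a$. Pad these words with $\iota$ to a common length $O(\log n)$, so that each ends with $\iota$. For arrows, use $\zeta(\iota)$. Let $\WW$ be the substitution $\hat b\mapsto W_b$.

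The next lemma controls orbits that are far from the intended ones. An \emph{$\eta$-run} of $a_1\cdots a_N$ is a sequence of points $x^0,\dots,x^N$ and charges $\gamma_1,\dots,\gamma_N$ in which each step is of one of two kinds. It is \emph{fined} if $\gamma_j\ge n^4/4$. It is \emph{regular} if
\[
|x^{j-1}|\le n^3,\qquad|x^j-a_j(x^{j-1})|\le\eta,\qquad\gamma_j\ge(\text{cost of $a_j$ at }x^{j-1})-\eta .
\]

\begin{lemma}\label{runs}
Let $\eta\le n^{-C}$. After adding charges over blocks and multiplying points and charges by $n^3$, an $\eta$-run of $\WW\zeta(w)$ becomes an $\eta'$-run of $w$, where $\eta'-n^C\eta$ is negligible.
\end{lemma}

\begin{proof}
Consider one $W_b$. Its copies of $\Theta$ and its cost relations have bounded length. Each of them has total charge at least $n^4/5$ if it contains a fined step, and at least $-n^C\eta$ otherwise. The only other cost letter is possibly $\hat b$, whose charge is at least $-2n^3$.

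If there is no fined step and the run starts outside $B(\lambda)$, the copies of $\Theta$ contribute at least $n^5\lambda^\ell/2=n^4/2$. So either the total charge of $W_b$ is at least $n^4/6$, or by Lemma \ref{correct}(b) the run starts in $B(\lambda)$ and follows $\hat b$, in value and in cost. If the first alternative occurs somewhere in $\WW\zeta(a)$, the rescaled step is fined. Otherwise it is regular.
\end{proof}

\subsubsection{Shears and switches}

\begin{lemma}\label{synth}
Let $\varphi$ be a smooth function of at most six coordinates other than $x_i$, whose derivatives of order $j\ge0$ are $O(n^{B(j+1)})$ on $B(2n^3)$. There is a word without cost letters, of length at most $n^{B'}$, whose value is a shear $x_i\pe\tilde\varphi$. The exponent $B'$ depends only on $B$, and:
\begin{itemize}
\item[(a)] On $B(n^3)$ the word is tame with exponent $B'$, and $\tilde\varphi-\varphi$ is negligible. If $\varphi$ is a polynomial of bounded degree near a point, this difference is negligible on the complex ball of radius $n^{-B'}$ about that point.
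\item[(b)] Where $x$ and $\varphi(x)$ are bounded, so are the prefixes, also on these complex balls.
\item[(c)] The prefixes are affine, with bounded linear part, in all coordinates except the arguments of $\varphi$ and an absolute number of auxiliary coordinates of our choice.
\end{itemize}
\end{lemma}

\begin{proof}
Let $t=x_j/n^4$, where $x_j$ is an argument. The matrix $A=\left(\begin{smallmatrix}2t&-1\\1&0\end{smallmatrix}\right)$, acting on two auxiliary coordinates, is a word of length $O(\log^3n)$. The entries of $A^m$ are Chebyshev polynomials, with $U_m(t)$ in the upper left corner. They are uniformly bounded within complex distance $1/m$ of $[-\frac12,\frac12]$.

Suppose the shear adding $P$ to the first auxiliary coordinate is a word. Conjugate it by $A^m$, and take the commutator with a linear shear into a third coordinate. We obtain the shear by $P\,U_m(t)$. Starting from a dyadic constant, we get the shear by any product of six such polynomials with a dyadic coefficient in $[-1,1]$.

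Cut $\varphi$ off outside $B(2n^3)$ and expand it in these products. The coefficients of degree above $n^{B+5}$ decay faster than any power of $n$, so we discard them. Divide the remaining sum into polynomially many equal parts, each with coefficients of total size at most one. Round the coefficients to $O(\log n)$ digits and compose the corresponding shears. All partial sums are bounded by $|\varphi|+O(1)$.

The approximation holds with as many derivatives as we wish. Taylor's formula and Cauchy's estimate then give the assertion about complex balls.
\end{proof}

Call a germ at $0\in\R^3$ \emph{switchable} if, to order $K$, it is a composition of fixed words and real polynomial shears that becomes the identity, to the same order, for another choice of the shears.

\begin{lemma}\label{switch}
The maps $H^\pm$ and all germs tangent to the identity are switchable.
\end{lemma}

\begin{proof}
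By Lemma \ref{jets}, $f$ has an inverse word $\bar f$ to order $K$. Products of shears that fix the origin, including the elements of $SL_3(\R)$, are switchable. So are their commutators with $f$. Among the resulting leading terms are intervals about zero of multiples of $x_2^j\partial_1$, of $x_1x_2^{j-1}\partial_1$ for $j\ge3$, and of $x_1^2\partial_1$. The last come from diagonal matrices. Sums of their $SL_3(\R)$-conjugates give all homogeneous fields of degree at least two. Induction on the degree gives all germs tangent to the identity.

For $U_a=\mathrm{diag}(a,1/a,1)$ we have $U_a^{-2}\circ F\circ U_a=F\circ\mathrm{diag}(1,a,1)$. Hence
\[
\bar f\circ H^-\circ T^-\circ U_a^{-2}\circ F\circ U_a\circ T^+
\]
is $\mathrm{diag}(1,a,1)$ to order $K$, and is the identity for $a=1$. Conjugating by a signed permutation gives $H^\pm$.
\end{proof}

\subsection{Creation of the cycle in a controlled way}\label{ss:cycle}

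\subsubsection{Two corrections}

We apply Lemma \ref{correct} with $k=r$ to get \emph{inner} paths, and with $k=K$ to get \emph{outer} paths. In each family, a \emph{node} is an occurrence of a symbol in one of the paths, with all final arrows identified. Nodes are determined by their labels.

When $\WW$ is applied to a cyclic word $(\hat b_t)$, we regard the vertices of the path replacing $\hat b_t$ as $t$ and $t+1$. A position in the new word is thus a pair: the current vertex, and the node about to be executed.

Given a cyclic word $\PP$, which we call the \emph{program}, put
\[
\PP_1=\zeta\PP,\qquad\PP_2=\zeta\,\WW^{\rm out}\PP_1,\qquad\PP_3=\WW^{\rm in}\PP_2 .
\]
The cycle $(a_s)$ of Section \ref{s:fam} is $\PP_3$, with arrows read as $\iota$. Positions in the three words are
\[
\tau,\qquad t=(\tau,\beta,i),\qquad s=(t,\alpha).
\]
Here $\beta$ is an outer node, $i$ is a position in the $\zeta$-word of its symbol, and $\alpha$ is an inner node. An outer arrow changes $\tau$ at the first step of its $\zeta$-word. Let $t^+=(\tau^+,\beta^+,i^+)$ be the position in $\PP_2$ after step $s$, and let $[t]=(\tau,\text{symbol of }\beta,i)$.

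A perturbation of $\PP_3$ is \emph{split} if it has the form
\begin{equation}\label{split}
X_s=X'(t,\text{symbol of }\alpha;\,p_\alpha,x,y)+X''(\alpha,[t];\,p_\beta,x,y)+X'''(\alpha,[t^+];\,p_{\beta^+},x,y).
\end{equation}
Each term is a polynomial of degree less than $r$ in the variables after the semicolon, and depends arbitrarily on those before it. The points $p_\alpha,p_\beta$ are the labels, and $y$ is a parameter.

If $\PP$ is tame and has bounded prefixes along an orbit, then by Lemma \ref{correct}(b) the same holds for $\PP_3$ along the orbit rescaled by $n^{-6}$. The rescaled values of the two words differ negligibly.

\begin{prop}\label{cancel}
Let $G$ be the value of $\PP_3$. Along such orbits, the error caused by a split perturbation $X$ is $v\circ G-DG\,v$, up to a negligible multiple of $|X|$. The field $v$ is polynomial, depends linearly on $X$, and has size $O(n^C|X|)$.
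\end{prop}

\begin{proof}
For $X'$, apply Lemma \ref{correct}(c) to each inner path. The field attached to a vertex $t$ is the same for the two paths that meet there, so the errors telescope.

For $X''$ and $X'''$, the inner path from $t$ to $t+1$ has error
\[
Y([t];p_\beta,x)+Y'([t+1],b_t;p_{\beta'},x),
\]
where $\beta'$ is the outer node at $t+1$. Note that $[t]$ determines the letter $b_t$. Add these errors over the $\zeta$-word of an outer node. Only the last term involves the label of the next node. There $b_t=\iota$, so we may count that term as an error made at the beginning of the next $\zeta$-word. At the end of the cycle, this reassignment changes the total by an expression of the form $v\circ G-DG\,v$.

The error of an outer node now depends only on its symbol, its vertex $\tau$ and, polynomially, its label. In coordinates rescaled by $n^3$, it is holomorphic and $O(n^C|X|)$ for $|x|\le n$. On bounded sets it therefore differs negligibly from a polynomial of degree $K$ in $x$. Lemma \ref{correct}(c) applies to the outer paths, and the errors telescope again.
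\end{proof}

\subsubsection{The table and the code}

Let $q$ be an absolute integer, chosen below. Take distinct primes $m_1,\dots,m_q\in[n,2n]$, and let $m$ be their product. Group the coordinates into \emph{registers}: two planes $\sA,\sB$; $q$ address planes; a line $\sM$; a cache line; two mailbox lines; and an absolute number of auxiliary lines $x_1,x_2,\dots$. This defines $d$.

The program has five parts,
\[
\PP=\Phi_0\;\mathcal X\;\Phi_1\;\mathcal X\;\Phi_2 .
\]
Each part consists of $m$ \emph{instructions}, indexed by an \emph{address} $j\in\Z/m$. All instructions are words of the same length, ending with $\iota$. An instruction of $\Phi_i$ is one letter followed by $\iota$'s. The \emph{table entry} $e_j$ lists the $j$th letters of $\Phi_0,\Phi_1,\Phi_2$ and says whether $j$ is first or last. The number of possible entries is bounded.

The address $j$ is stored as the points $e^{2\pi\sqrt{-1}\,j/m_\nu}$ of the address planes. The $j$th instruction of $\mathcal X$ depends only on $e_j$, and does two things:
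\begin{itemize}
\item it adds to the cache a number coding $e_j$, multiplied by a product of $q$ plateau functions that detects the stored address $0$;
\item it rotates the address planes so as to subtract one from the stored address.
\end{itemize}
By Lemma \ref{synth} and \eqref{comm}, this is a word whose length has an absolute exponent, independent of $q$. Up to negligible terms, near a stored address $j$ the word $\mathcal X$ adds the code of $e_j$ to the cache and changes nothing else. Conjugation by a sign change makes it subtract this code instead.

A position $\tau$ consists of a part, an address, and an offset within the $\zeta$-image of the instruction. The letter of $\PP_1$ at $\tau$ is determined by the part, the table entry and the offset. So is the preceding letter, because instructions end with $\iota$.

The \emph{code} $p_s\in\R^d$ of the position $s$ has $p_\alpha$ in $\sA$, $p_\beta$ in $\sB$, and the address in the address planes. In $\sM$ it has a number coding the part, the offset, the symbol of $\beta$ and $i$. Its other coordinates are zero. The possible values of each register are bounded and $n^{-B}$-separated, with $B$ absolute. Hence plateau functions of a few registers fall under Lemma \ref{synth}.

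Any injective map on a set of joint values of a few registers can be realized, near those values, by translations. To do so, add to $x_1$ a number coding the old value, shift the registers by plateau functions of $x_1$, and subtract the same number from $x_1$, now reading it from the new value. We call this a \emph{move}.

\subsubsection{The program}

Put $\rho=S^{-50}$, with $S$ as chosen below. For an auxiliary coordinate let $\xi_j=x_j/\rho$. For any other coordinate, let $\rho\xi_j$ be a smooth function of its register that equals $x_j-c_j$ near each possible value $c$ and vanishes away from these values. The program performs the following six phases. All its shears are realized by Lemma \ref{synth}.

\smallskip\noindent\emph{1. Toll.} This phase has value $\id$ and cost
\begin{equation}\label{toll}
S^{-12}(\sigma\,\xi_1+\rho\,\xi_2)+\rho\sum_j(\xi_j/n)^\ell .
\end{equation}
Here $\sigma$ is a plateau function of $\sA$, with $|\sigma|\le1$, equal to $\sigma_s$ near $p_\alpha$.

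For the first term, multiply $x_2$ by $\rho$, add $\sigma x_1$ to it, and multiply all coordinates by $S^{-4}$. Then \emph{magnify} $x_2$ by $S^{-8}/\rho$, charge the cost $x_2$, and undo these operations.

For the $j$th term of the sum, start from a translation by $\rho$. Take $\ell$ commutators with auxiliary shears $x_b\pe(\xi_j/n)x_a$, and one with a cost letter. Each of these shears is $x_b\pe\rho\xi_jx_a$ conjugated by a dilation of $x_b$.

\smallskip\noindent\emph{2. Checks.} A check is a commutator with value $\id$ whose cost is a nonnegative plateau function. For each register, we charge $0$ near its allowed initial values and $1$ outside slightly larger neighbourhoods, inside which $\rho\xi_j$ is the exact deviation. One more check, on $(\sA,\sM)$, charges $1$ unless $\alpha$ is the final node or belongs to the inner path of the correct letter. That letter is $b_t$ or $b_{t-1}$, according to the vertex of $\alpha$, and $\sM$ determines both.

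\smallskip\noindent\emph{3. Reading.} Write the symbol of $\alpha$ in both mailboxes.

\smallskip\noindent\emph{4. Moving $t$.} Load the table entry with $\mathcal X$. Check, as in phase 2, that $\sB$, $\sM$ and the entry are consistent with a position of $\PP_2$. If the mailbox holds an arrow, update $(\sB,\sM)$ by a move as $t\mapsto t\pm1$ requires. The entry contains the information needed, including whether the part changes. For a fixed entry and mailbox, this update is injective. Unload the entry with the second copy of $\mathcal X$. Finally, shift the address by one move in each plane. The shift is $0$ or $\pm1$, and can be read from the mailbox and the new value of $\sM$.

\smallskip\noindent\emph{5. Applying the letter.} For each letter $a$, perform a word that acts on the deviations by $\xi\mapsto a(\xi)$ if the mailbox holds $a$, and trivially otherwise. Let $\chi$ be the plateau function detecting $a$ in a mailbox that is not the target of $a$.

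For $T^\pm$ and the $E$'s, use the shears by $\pm\rho\chi$ and $\pm\rho\chi\xi_j$. For $Q^\pm$, conjugate $x_1\pe\pm\chi x_2x_3$ by a dilation of $x_1$. For $H^\pm$, use Lemma \ref{switch}, letting $\chi$ select between the two choices of shears. The polynomials are cut off outside a fixed cube.

For $F$, apply $x_1\pe1-\chi$, then $F$, then $x_1\pe\chi-1$. If $\chi=0$, follow this by $\bar f\circ H^-$, which restores the identity. If $\chi=1$, follow it by $\log_2(1/\rho)$ doublings of $x_1$. Lemma \ref{switch} provides both options.

\smallskip\noindent\emph{6. Moving $\alpha$.} Erase the mailboxes. Replace $\alpha$ by its successor, with a move that also reads $\sM$. The value of $\sM$ determines the path that follows the final node and the path that precedes it, so this move is injective.

\smallskip
Apart from the two copies of $\mathcal X$, these phases do not depend on the table. Their total length is $O(n^{C_0})$, where $C_0$ is absolute and independent of $q$ and of the exponent of $S$. We choose $q>C_0$. The phases then fit into $\Phi_0,\Phi_1,\Phi_2$, after padding with $\iota$. This defines the table, then $\mathcal X$, and then $\PP$.

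The length $N$ has an absolute exponent. We choose a power $S$ of $n$, with absolute exponent, that exceeds $n^{10}N$ and all the bounds $n^{B'+10}$ arising from Lemma \ref{synth}. Next we choose $\ell$ so that $n^\ell\ge S^{100}$, and define $R'\in[n,n^2]$ by $\rho(R'/n)^\ell=S^{-9}$.

\begin{prop}\label{program}
The program has the following properties.
\begin{itemize}
\item[(a)] Let $x=p_s+\rho\xi$, where $\xi$ is real with $|\xi|\le R'$, or complex with $|\xi|\le n$. Then $\PP$ is tame at $x$, and its prefixes are bounded. Up to negligible terms, its value is $p_{s+1}+\rho\,a_s(\xi)$ and its cost is \eqref{toll}.
\item[(b)] For $|\xi|\le n$, each prefix differs from its value at $\xi=0$ by $O(S^2\rho)$, except while $x_2$ is magnified in the toll. At that stage the prefix is $O(S^{-4})$, and the difference is $S^{-12}\sigma_s\xi_1V+O(S^2\rho)$, with $V$ bounded and independent of $s$.
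\item[(c)] $\PP$ is a concatenation of pieces of two types. In the first type, the prefixes are affine in $\sA$, this register holds $p_\alpha$, and the values of the others depend only on $t$ and the symbol of $\alpha$. In the second type, the prefixes are affine in $\sB$. Either $\sB$ holds $p_\beta$ and the other values depend only on $(\alpha,[t])$, or the same is true with $t^+$ in place of $t$.
\item[(d)] For $\eta\le n^{-C}$, every $\eta$-run of $\PP$ has total charge at least $-S^{-11}$. The total is at least $2^{-\ell-1}S^{-9}$ unless the run starts in some $p_s+\rho B(R'/2)$.
\end{itemize}
\end{prop}

\begin{proof}
On the orbits in (a), each shear is applied where its defining function is locally a polynomial. Lemmas \ref{synth} and \ref{switch} give (a), since the deviations in phase 5 are $O(\rho n^4)$. Although the number of shears depends on $K$, each complete shear has bounded derivative on these orbits. So the exponent of tameness does not depend on $K$.

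For $|\xi|\le n$, the deviations between shears are $O(\rho n^2)$ outside the magnified stage, and inside a shear they grow by a factor of at most $n^{B'}$. The magnified stage is linear. This proves (b).

For (c), the operations that read $\sA$ are the first term of the toll, the toll terms and checks involving $\sA$, phases 3 and 6, and the letters $E^\pm_{1j}$ with $x_j$ in $\sA$. None of them reads $\sB$, and none occurs during phase 4. They form the pieces of the second type. All other operations form pieces of the first type. Lemma \ref{synth}(c) gives the assertions about prefixes.

For (d), note that $\PP$ has boundedly many cost letters. A run with a fined step therefore has charge at least $n^4/5$. Suppose all steps are regular. The toll and each check consist of boundedly many shears and linear maps, tame on $B(n^3)$. So the charge of each is at least its intended cost, up to $n^C\eta$ and a negligible term, wherever it starts.

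Let $\xi^*=\max_j|\xi_j|$. Then \eqref{toll} is at least $\rho(\xi^*/n)^\ell-2S^{-12}\xi^*$. This is always at least $-2S^{-12}n^2$, and it is at least $\frac34\,2^{-\ell}S^{-9}$ when $\xi^*\ge R'/2$. If $\xi^*<R'/2$ and no check charges $1$, the registers are within $\rho R'/2$ of consistent values. Such values form a code $p_s$.
\end{proof}

\subsection{Induction procedure}\label{ss:ind}

We now prove Proposition \ref{renorm}. Put $\kappa=n^{-6}S^{-12}$. Let $x^j(s,\xi)$ be the orbit of $n^{-6}(p_s+\rho\xi)$ under the unperturbed word $\PP_3$. These orbits are tame and bounded for the $\xi$ in Proposition \ref{program}(a). We choose $R$ so that the real ones stay in $B(R-1)$, also when a label is replaced by any point of a fixed cube containing all labels and the origin.

\paragraph{The charts.} Define
\[
\Psi_s(y)=\sum_j\psi_j(x^j(s,0),y,0).
\]
Let $\bar\Psi$ be the mean of the $\Psi_s$, and solve $\theta_{s+1}-\theta_s=\Psi_s-\bar\Psi$ with $\theta_0=0$. Then $\|\theta_s\|_r=O(S^{-38})$. The convex function
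\[
c(y)=N(u+S^4y^2)+\bar\Psi(y)
\]
has its minimum at a point $y_*=O(S^{-44})$, and $c(y_*)=Nu+O(NS^{-40})$.

Below we define a number $\kappa'=\kappa(1+O(NS^{-40}))$. Determine $\lambda'>0$, $u'$ and $\eps'$ by
\[
\tfrac12c''(y_*)\lambda'^2=S^4\kappa',\qquad u'=c(y_*)/\kappa',\qquad\eps'=\eps\kappa'/\lambda' .
\]
Then $\lambda'=(1+o(1))(\kappa/N)^{1/2}\le S^{-6}$ and $\eps'<\eps$. Assertion (b) follows from the formula for $u'$.

Let $v$ be the field that Proposition \ref{cancel} associates with $X$, and let $\omega=n^{-C_2}$. Define $\phi_s(\xi,y',w')=(x,y,w)$ by
\begin{gather*}
x_0=n^{-6}(p_s+\rho\xi),\qquad y_0=y_*+\lambda'y',\\
x=x_0+v(x_0,y_0),\qquad y=y_0+\eps\,\theta_s(y_0),\qquad w=\Gamma_{N-1}(x,y,0)+\omega w'.
\end{gather*}
These formulas extend to $B(2n^4)\times[-2,2]\times\R^{d'}$. By tameness, a point of $\phi_s(\Omega)$ starts a round that stays in $\Omega_0$. Define $g'_s$ by reading this round in the charts. This gives (a), and all the data depend continuously on $g$. We must check that $g'$ is a system.

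\paragraph{The $x$-component.} During a round, $y$ changes by $O(n^C\eps)$. After the first step, $w=O(\delta)$. Apply Lemma \ref{pert} with $\eta=O(n^{C+C_1}\delta)$. On $\Omega_0$, the perturbation $\Delta'_s$ is the rescaled first-order effect of $X$, $v$ and $Z$, the last evaluated at $w=0$, plus a remainder whose $C^r$ norm is
\begin{equation}\label{rem}
O\big(n^{C+2C_1}\delta^2+n^{C+C_1-r}\delta+n^C\omega\delta\big)+\text{negligible}.
\end{equation}
By Proposition \ref{cancel}, the effects of $X$ and $v$ cancel up to a negligible term.

Consider the effect of one $Z_j$. The position $j$ comes from a piece of the program as in Proposition \ref{program}(c). Let $p$ be the label in which that piece is affine. Up to negligible terms, the later pieces transport the error by the identity or by $Da_s$. With the values of the other registers fixed, the effect of $Z_j$ is therefore
\[
A(p,\xi)\,Z_j\big(z(p,\xi),\,y_*+\lambda'y',\,0\big).
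\]
Here $A$ and $z$ are holomorphic for $|p|,|\xi|\le n$, with $A=O(n^C)$ and $z=O(1)$. Indeed, on this domain the prefixes of the piece are $O(n)$, so after rescaling they lie in the cubes where Lemma \ref{correct}(b) applies.

The derivatives of order $i\le r$ of this expression in $(p,\xi,y')$ are $O(n^{C-i}\delta)$. It is thus a polynomial of degree less than $r$, with coefficients $O(n^C\delta)$, plus a remainder that is $O(n^{C-r}\delta)$ in $C^r$. By Proposition \ref{program}(c), the polynomial is of one of the three forms in \eqref{split}. Summing over $j$ gives the new split part.

Choose $C_1$ so that the coefficients of this split part are at most $n^{C_1}\delta$. Then choose $C_2$, $r$, $\delta$ and $K$, in that order, so that \eqref{rem} is less than $\delta/n$. This gives the bound on $Z'_s$. On all of $\Omega$, tameness gives $|\Delta'_s|\le n^{C+C_1}\delta+\text{negligible}\le\sqrt\delta$.

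\paragraph{The $w$-component.} The last letter of $\PP_3$ is the identity. So $\omega\Gamma'_s$ is the difference of the values of $\Gamma_{N-1}$ at two points that are $O(n^{C+C_1}\delta)$ apart. As in Lemma \ref{pert}, its $C^r$ norm is $O(n^{C+C_1}\delta^2+n^{C-r}\delta)$. This is at most $\omega\delta$ for suitable $r$ and $\delta$.

\paragraph{The $y$-component.} For the same reason, we may compute the increment of $y$ along the unperturbed orbit, with $y=y_0$ and $w=0$. The discrepancy is less than $\eps\kappa S^{-45}$ in $C^r$, once $C_2$ and $r$ are large and $\delta$ is small. After division by $\eps$, and taking the $\theta_s$ into account, the increment is the sum of
\[
c(y_0),\qquad\text{the cost of $\PP_3$},\qquad\sum_j\big[\psi_j(x^j(s,\xi),y_0,0)-\psi_j(x^j(s,0),y_0,0)\big].
\]
We estimate these three terms in $C^r$ on $\Omega_0$.

The first is $\kappa'(u'+S^4y'^2)+O(NS^{-40}\lambda'^3)$, and this remainder is $O(\kappa S^{-45})$.

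The second is $n^{-6}$ times \eqref{toll}, plus negligible terms and the costs of the copies of $\Theta$. Those copies are evaluated at points of size $O(n^{-3})$ in their own coordinates, so they contribute $O(Nn^{-3\ell})$. The total is $\kappa\sigma_s\xi_1+O(\kappa S^{-45})$.

In the third, by Proposition \ref{program}(b), the positions outside the magnified stage contribute $O(\kappa S^{-45})$. At a position in the magnified stage, $x^j(s,\xi)$ is within $O(S^{-4})$ of a point independent of $s$, and
\[
x^j(s,\xi)-x^j(s,0)=\kappa\sigma_s\xi_1V_j+O(\kappa S^{-4}),
\]
with $V_j$ bounded and independent of $s$. Expand $\psi_j$ to first order at that point and at $y_*$. These positions together contribute $\kappa\vartheta\sigma_s\xi_1+O(\kappa S^{-43})$, where $\vartheta=O(NS^{-40})$ does not depend on $s$.

We set $\kappa'=\kappa(1+\vartheta)$. This is not circular, since $\vartheta$ does not involve $\lambda'$. We conclude that $\|\psi'_s\|_r\le S^{-40}$.

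On all of $\Omega$, the third term is $O(NS^{-40})=O(\kappa S^{-27})$. The sum in \eqref{toll}, multiplied by $n^{-6}$, lies between $0$ and $d\kappa S^3$. This gives the bounds on $\psi'_s$ in $(H_2)$. Hence $g'$ is a system.

\paragraph{Rounds outside the charts.} It remains to prove (c). Any round, with charges $\sigma_jx_1$, is a $\sqrt\delta$-run of $\PP_3$. Applying Lemma \ref{runs} twice turns it into a run of $\PP$, to which Proposition \ref{program}(d) applies. The terms $u$ and $\psi_j$ contribute at least $-2NS^{-20}$ to the increment of $y/\eps$. There are three cases.

If $x$ lies in none of the cubes $n^{-6}(p_s+\rho B(R'/2))$, the total charge is at least $2^{-\ell-1}n^{-6}S^{-9}\ge2S^{-10}$.

If $x$ lies in one of them but $y$ is outside the range of the chart, then $|y|\ge\lambda'/2$ throughout the round. The terms $S^4y^2$ contribute at least $S^4\kappa/5\ge2S^{-10}$, while the total charge is at least $-S^{-11}$.

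Otherwise $x$ and $y$ are both in the range of the chart. The two preceding letters are identities, so the two preceding steps start in $\Omega_0$. It follows that $|w-\Gamma_{N-1}(x,y,0)|=O(n^{C_1}\delta^2)<\omega$, and the round starts in the chart.

This completes the proof of Proposition \ref{renorm}.\qed

\section{Proof of Theorem \ref{main}}\label{s:proof}

Given a system, renormalize it for as long as $-S^{-20}\le u\le n^3$. Call it \emph{positive} if the process stops with $u>n^3$, \emph{negative} if it stops with $u<-S^{-20}$, and \emph{critical} if it never stops. By continuity and Proposition \ref{renorm}(b), being positive and being negative are open conditions.

\begin{prop}\label{tri}
If a system is not negative, each of its segments changes $y$ by at least $-5Nn^2\eps$. A positive system has no infinite segment. A critical system has arbitrarily long segments, but no periodic one.
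\end{prop}

\begin{proof}
We prove the first assertion by induction on the length of the segment, for all systems that are not negative at once. If $u>n^3$, every step increases $y$ by at least $\eps$, and there is nothing to prove.

Otherwise, each step changes $y$ by at least $-2n^2\eps$. After discarding at most $2N$ steps at the ends, the segment consists of rounds, each preceded by two steps. Call a round \emph{bad} if it does not start in a chart. A maximal string of other rounds corresponds to a shorter segment of $g'$. By induction it changes $y$ by at least
\[
-5Nn^2\kappa'\eps-O(\eps S^{-38})\ge-\eps S^{-11}.
\]
Each such string, except the last, is followed by a bad round, which adds at least $\eps S^{-10}$. The total change is therefore at least
\[
-5Nn^2\eps+\tfrac12\eps S^{-10}\cdot\#\{\text{bad rounds}\}.
\]

Since $y$ is bounded, an infinite segment has finitely many bad rounds. So it induces an infinite segment of $g'$. For a positive system, this eventually contradicts the fact that every step increases $y$ by at least $\eps$ when $u>n^3$.

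A periodic segment has no bad rounds, and induces a periodic segment of $g'$ whose period is $N$ times smaller. For a critical system this could be repeated forever, which is absurd. Finally, one step of the $j$th renormalization gives a segment of length $N^j$.
\end{proof}

\paragraph{The model arc.} Put $m_0=2d+1$ and $d'=\dim M-d-1$. Choose points $c_s\in\R^d$ at mutual distances greater than $10n^4$. Choose a smooth compactly supported map $G_0$ of $\R^d$ with
\[
G_0(c_s+x)=c_{s+1}+a_s(x)\qquad\text{for }x\in B(R').
\]
Write $w=(w_1,w_2)$ with $w_1\in\R^d$. For small $b>0$, the formula
\[
(x,w)\mapsto(G_0(x)-bw_1,\ bx,\ bw_2)
\]
defines an orientation-preserving diffeomorphism. By the disc theorem \cite{P}, its restriction to a large ball extends to a diffeomorphism $\mathcal H$ that is isotopic to the identity with compact support. Let $\mathcal H_y$ be such an isotopy, equal to $\mathcal H$ for $|y|\le1$ and to the identity for $|y|\ge2$.

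Let $\Omega_s$ be the translate of $\Omega$ by $c_s$, and write $z=(x,w)$. For $u\in[-1,2n^3]$, choose a smooth family of functions $\varphi_u(z,y)\ge-2n^2$ such that:
\begin{itemize}
\item on $\Omega_s$, in the coordinate $x$ centred at $c_s$, we have $\varphi_u=u+S^4y^2+\sigma_sx_1+\psi_s(x)$, where $0\le\psi_s\le S^3$ and $\psi_s=0$ on $B(R)$;
\item $\varphi_u\ge S^2/2$ unless $x\in\bigcup_s(c_s+B(R'))$, $|y|\le1$ and $|w|\le2$;
\item $\varphi_u=S^2$ outside a compact set contained in $\{|y|<3\}$.
\end{itemize}
For small $\eps$, the map
\[
F_u(z,y)=\big(\mathcal H_y(z),\ y+\eps\,\varphi_u(z,y)\big)
\]
is a diffeomorphism. It is the translation by $\eps S^2$ in $y$ outside a compact subset of the interior of a box $\mathcal B_0=\{|z|\le\varrho,\ |y|\le3\}$.

Let $f_*$ be the time-one map of a Morse--Smale gradient field on $M$. Along an orbit from a source to a sink, take a flow box $\mathcal B=\{|z|\le2\varrho,\ |y|\le4\}$ in which $f_*$ is this translation. We take it so thin that all its orbits go from that source to that sink and cross $\mathcal B$ only once. Replace $f_*$ by $F_u$ in $\mathcal B$, and let $u=u(\mu)$ decrease linearly from $2n^3$ to $-1$. This is a $C^\infty$ arc. Let $\mathcal U$ be a small neighbourhood of it in $C^0([0,1],\mathrm{Diff}^r(M))$.

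\paragraph{Dynamics of the arcs in $\mathcal U$.} Let $(f_\mu)\in\mathcal U$. The restrictions of $f_\mu$ to the $\Omega_s$ form a system, with $X=0$ and $u=u(\mu)$, which depends continuously on $\mu$. It is positive at $\mu=0$ and negative at $\mu=1$. Let $\mu^*$ be the first parameter at which it is not positive. Both conditions are open, so $0<\mu^*<1$ and the system at $\mu^*$ is critical.

Fix $\mu\le\mu^*$, and consider a forward orbit that stays in $\mathcal B$. Call a step \emph{expensive} if it increases $y$ by at least $\eps S^2/3$. A step that is not expensive either starts in some $\Omega_s$ or starts with $1<|w|\le2$. In both cases it ends with $w$ small, so a step of the latter kind can only come first or follow an expensive step. By Proposition \ref{tri}, $y$ falls by at most $6Nn^2\eps<\eps S$ between expensive steps. Hence there are finitely many expensive steps, and the orbit is eventually an infinite segment of the system.

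Consequently, no forward orbit stays in $\mathcal B$ when $\mu<\mu^*$. At $\mu^*$, the maximal invariant set in $\mathcal B$ has no periodic points. It is nonempty, by compactness and the existence of arbitrarily long segments. So it contains an infinite minimal set, which proves (d).

Outside $\mathcal B_0$, the map $f_\mu$ agrees with a diffeomorphism $\tilde f_\mu$ that is $C^1$-close to $f_*$, and hence Morse--Smale. A forward orbit of $f_\mu$ that meets $\mathcal B_0$ either stays in $\mathcal B$, or leaves through the top and converges to the sink without returning. The analogous statement holds for backward orbits and the source.

For $\mu\le\mu^*$, it follows that $f_\mu$ and $\tilde f_\mu$ have the same periodic points, and that the invariant manifolds of the saddles avoid $\mathcal B_0$. These manifolds therefore coincide for the two maps. This proves (b) and (c). For $\mu<\mu^*$, every orbit meeting $\mathcal B_0$ goes from the source to the sink. So the two maps also have the same non-wandering set, and $f_\mu$ is Morse--Smale. This proves (a) and completes the proof of Theorem \ref{main}.\qed

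\begin{thebibliography}{99}\small
\bibitem{AL} E. Anders\'en and L. Lempert, \emph{On the group of holomorphic automorphisms of $\mathbb C^n$}, Invent. Math. 110 (1992).
\bibitem{BC} M. Ben-Or and R. Cleve, \emph{Computing algebraic formulas using a constant number of registers}, SIAM J. Comput. 21 (1992).
\bibitem{B} P. Berger, \emph{Generic family with robustly infinitely many sinks}, Invent. Math. 205 (2016).
\bibitem{BDV} C. Bonatti, L. J. D\'iaz and M. Viana, \emph{Dynamics beyond uniform hyperbolicity}, Springer, 2005.
\bibitem{Ch} A. Chenciner, \emph{Bifurcations de points fixes elliptiques. I. Courbes invariantes}, Publ. Math. IH\'ES 61 (1985).
\bibitem{DRS} B. Durand, A. Romashchenko and A. Shen, \emph{Fixed-point tile sets and their applications}, J. Comput. System Sci. 78 (2012); arXiv:0910.2415.
\bibitem{G} P. G\'acs, \emph{Reliable cellular automata with self-organization}, J. Stat. Phys. 103 (2001).
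\bibitem{HMS1} V. Horita, N. Muniz and P. R. Sabini, \emph{Non-periodic bifurcations of one-dimensional maps}, Ergodic Theory Dynam. Systems 27 (2007).
\bibitem{HMS2} V. Horita, N. Muniz and P. R. Sabini, \emph{Non-periodic bifurcations for surface diffeomorphisms}, arXiv:1211.6682.
\bibitem{KV} K. Khodjasteh and L. Viola, \emph{Dynamically error-corrected gates for universal quantum computation}, Phys. Rev. Lett. 102 (2009).
\bibitem{LR} R. Leplaideur and I. Rios, \emph{Kupka--Smale diffeomorphisms at the boundary of uniform hyperbolicity: a model}, arXiv:1512.06967.
\bibitem{NP} S. Newhouse and J. Palis, \emph{Cycles and bifurcation theory}, Ast\'erisque 31 (1976), 43--140.
\bibitem{NPT} S. Newhouse, J. Palis and F. Takens, \emph{Bifurcations and stability of families of diffeomorphisms}, Publ. Math. IH\'ES 57 (1983), 5--71.
\bibitem{P} R. Palais, \emph{Extending diffeomorphisms}, Proc. Amer. Math. Soc. 11 (1960).
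\bibitem{T} D. Turaev, \emph{Maps close to identity and universal maps in the Newhouse domain}, Comm. Math. Phys. 335 (2015).
\end{thebibliography}

\end{document}
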